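\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notations}[theorem]{Notations}
\newtheorem{parag}[theorem]{}
\theoremstyle{remark}
\newtheorem*{smallremark}{Remark}
\renewcommand{\theequation}{E\arabic{equation}}

\newcommand{\Nat}{\mathbb{N}}
\newcommand{\Integ}{\mathbb{Z}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\tK}{\mathsf{K}}
\newcommand{\tT}{\mathsf{T}}
\newcommand{\tO}{\mathsf{O}}
\newcommand{\tX}{\mathsf{X}}
\newcommand{\knot}{\mathcal{K}}
\newcommand{\sg}[1]{\langle #1 \rangle}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Distributed semigroups and unicuspidal spheres]
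{Distributed semigroups and unicuspidal spheres\\ in the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Borodzik and Livingston, the semigroup of a unicuspidal rational
plane curve of degree $d$ has exactly $(j+1)(j+2)/2$ elements in $[0,jd]$ for
$0\le j<d$. We find all semigroups of plane branches with this property, for every
degree and every number of Newton pairs. They are the semigroups of the curves of
Kashiwara, Tono and Orevkov, together with two infinite series which no curve
realizes. It follows that a smooth sphere in $\proj^2$ with one cusp, satisfying the
genus formula, has the degree and the cusp of an algebraic curve, with at most two
exceptions.
\end{abstract}

\maketitle

{\noindent\bf Introduction.}

\medskip
A {\it branch semigroup\/} is the semigroup of a singular irreducible germ of a plane
curve. Given a branch semigroup $\Gamma$ and an integer $d\ge3$, call the pair
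$(\Gamma,d)$ {\it distributed\/} if $\Gamma$ has $(d-1)(d-2)/2$ gaps and
$$
|\Gamma\cap[0,jd]|=(j+1)(j+2)/2\qquad\text{for } 0\le j\le d-3 .
$$
The {\it type\/} of a unicuspidal rational curve $C\subset\proj^2$ of degree $d\ge3$
is the pair $(\Gamma,d)$, where $\Gamma$ is the semigroup of the cusp. Fern\'andez de
Bobadilla, Luengo, Melle-Hern\'andez and N\'emethi conjectured \cite{FLMN1}, and
Borodzik and Livingston proved \cite{BL}:
\begin{enumerate}
\item \it The type of a unicuspidal rational curve is distributed.
\end{enumerate}
Our subject is the converse: {\it which pairs are distributed, and which of them come
from curves?}

The known curves are due to Kashiwara, Tono and Orevkov. Their types form four series,
denoted $\tK$, $\tT_1$, $\tT_2$ and $\tO$ in Section~1. There we also define two series
$\tX_1$ and $\tX_2$, of degrees $16m+1$ and $18m+2$ ($m\ge1$).
We prove (cf.\ Theorems \ref{main} and \ref{spheres}):
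\begin{enumerate}\addtocounter{enumi}{1}
\item {\it A pair is distributed if and only if it belongs to one of the series
$\tK$, $\tT_1$, $\tT_2$, $\tO$, $\tX_1$, $\tX_2$.}
\item {\it A distributed pair is the type of a unicuspidal rational curve if and only
if it belongs to neither $\tX_1$ nor $\tX_2$.}
\item {\it Let $\Sigma\subset\proj^2$ be a $2$-sphere of degree $d$, smoothly embedded
except at one point, where it is modelled on a branch with $\delta=(d-1)(d-2)/2$.
Then $\Sigma$ has the type of an algebraic curve, except possibly for one type of
degree $20$ and one of degree $273$.}
\end{enumerate}
No complex or symplectic structure is involved in (4). We do not know whether the two
exceptional spheres exist.

The starting point of this work was the paper \cite{DM} of Daigle and
Melle-Hern\'andez. They attach a pencil $\Lambda_C$ to a unicuspidal rational curve
$C$, and show that it is a pencil of rational curves exactly when the self-intersection
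$\tilde\nu(C)$ of $C$ on its minimal resolution is nonnegative. They observe that the
known curves have this property. By (2), the inequality $\tilde\nu\ge0$ is a numerical
consequence of (1); see \ref{pencil}.

Curves with one Newton pair were classified in \cite{FLMN2}, and the corresponding
smooth problem, for torus knots, is treated in \cite{AGLL}. Distributed pairs with two
Newton pairs were studied by Liu \cite{Liu} and Bodn\'ar \cite{Bod}. The two
non-realizable pairs met there are the first members of $\tX_1$ and $\tX_2$.
DeVleming and Singh \cite{DS} classified the curves of degree at most $30$, and Palka
and Pe{\l}ka \cite{PP} classified rational cuspidal curves assuming the Negativity
Conjecture.

The proof that (2) lists all distributed pairs is elementary and uses none of these
classifications. It works from both ends of the sequence of generators of $\Gamma$.
The first generators follow Kashiwara's pattern up to a certain level (Section~4). The
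last generator defines a binary quadratic form, and the main point is that this form
represents $1$ whenever its determinant is at least $2$ (Section~3). Section~5 compares
the two descriptions.

\bigskip
\noindent{\bf Conventions.}
The ground field is $\mathbb C$, and $0\in\Nat$. We put $T_j=(j+1)(j+2)/2$ for all
$j\in\Integ$, so $T_j\ge0$. The fractional part of $x$ is $\{x\}$.

\section{Definition of the six series}

\begin{notations}\label{semigroups}
We recall some classical facts (see \cite{Wall}). The branch semigroups are the
semigroups $\Gamma=\sg{\beta_0,\dots,\beta_g}$, $g\ge1$, such that, with
$e_k=\gcd(\beta_0,\dots,\beta_k)$ and $n_k=e_{k-1}/e_k$,
$$
e_g=1,\qquad \beta_1/e_1\ge2,\qquad n_k\ge2\ \ (1\le k\le g),\qquad
\beta_{k+1}>n_k\beta_k\ \ (1\le k<g).
$$
The $\beta_k$ are then the minimal generators. These conditions are unchanged when
$\beta_0$ and $\beta_1$ are exchanged, and {\it we allow both orders}. The multiplicity
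is $\mu=\min(\beta_0,\beta_1)$.

Let $\Gamma_k=\frac1{e_k}\sg{\beta_0,\dots,\beta_k}$, so that $\Gamma_0=\Nat$. Let
$\phi_k$ be the largest integer not in $\Gamma_k$. For real $y$ let $R_k(y)$ be the
number of elements $\le y$ of $\Gamma_k$, and put $R=R_g$. Each element of
$e_k\Gamma_k$ is uniquely of the form $e_{k-1}\gamma+h\beta_k$ with
$\gamma\in\Gamma_{k-1}$ and $0\le h<n_k$, and
\begin{equation}\label{frob}
e_k\phi_k=e_{k-1}\phi_{k-1}+(n_k-1)\beta_k .
\end{equation}
For $\gamma\in\Integ$, exactly one of $\gamma$ and $\phi_k-\gamma$ lies in $\Gamma_k$.
So $\phi_k$ is odd, $\Gamma_k$ has $(\phi_k+1)/2$ gaps, and
\begin{equation}\label{symm}
R_k(y)=\lfloor y\rfloor+\tfrac{1-\phi_k}2+R_k(\phi_k-\lfloor y\rfloor-1)
\qquad\text{for all real } y .
\end{equation}
\end{notations}

\begin{parag}\label{markov}
A {\it Markov pair\/} is a pair $(a,b)$ of positive integers with $a^2+b^2+1=3ab$.
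These are the pairs of consecutive terms of $1,1,2,5,13,34,\dots$, in either order. Put
$a^*=3b-a$. Then $(a^*,b)$ is a Markov pair, $aa^*=b^2+1$ and $\gcd(a,a^*)=1$. We have
$b/3<a<2.62\,b$. Moreover $\min(a/b,b/a)$ is at most $1/2$ if $b\ge2$, and at most
$2/5$ if $b\ge5$.
\end{parag}

\begin{definition}\label{types}
(a) A pair $(\Gamma,d)$ belongs to $\tK$ if, for one of the two orders of
$\beta_0,\beta_1$, there is a Markov pair $(a,b)$ such that, with $D_k=an_1\cdots n_k$,
$$
d=D_g/b,\qquad \beta_k/e_k=(D_{k-1}D_k-\kappa_k)/b^2\quad(1\le k\le g),
$$
where $\kappa_1=\dots=\kappa_{g-1}=1$, and either $b=\kappa_g=1$ or
$(n_g,\kappa_g)\in\{(b^2,0),(b,-b)\}$.

(b) The series $\tO$ consists of the pairs
$\big(\sg{np,\,nq,\,npq+1},\ n(p+q)/3\big)$, where $n\in\{3,6\}$, $0<p<q$ and
$p^2-7pq+q^2=1$. The descent $(p,q)\mapsto(7p-q,p)$ shows that $p,q$ are consecutive
terms of $1,7,48,329,\dots$

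(c) Let $m\ge1$ and take $p,q,D,b,r$ from a row of this table:
$$
\begin{array}{c|cccc|l}
 & (p,q) & D & b & r & \\ \hline
\tT_1 & (D-1,\,D) & \ge3 & 1 & 1 & \\
\tT_2 & (\frac{D-1}4,\,D) & \ge9 & 2 & 1 &
  D\equiv1 \bmod 4;\ \ m=1\text{ or }m\equiv3 \bmod 4\\
\tX_1 & (2,7) & 4 & 1 & 1 & \\
\tX_2 & (2,3) & 3 & 1 & 2 &
\end{array}
$$
Put $n=Dr$ and $t=(n-r^2)/b^2$. The series named in that row consists of the pairs
$$
d=\frac{r(mD^2+1)}b,\qquad
\Gamma=\Big\langle mnp,\ mnq,\ \frac{n(mD^2+1)}{b^2},\ \frac{d^2+t}n\Big\rangle ,
$$
where the third generator is omitted if $m=1$.
\end{definition}

\begin{parag}\label{known}
{\it Every pair in $\tK$, $\tT_1$, $\tT_2$ or $\tO$ is the type of a unicuspidal
rational curve, and hence is distributed.}
The curves are those of Kashiwara \cite{Kas} for $\tK$, of Tono \cite{Tono} for $\tT_1$
and $\tT_2$, and of Orevkov \cite{Or} for $\tO$. Their degrees and cusps are written
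out in \cite[\S\S4--7, 9]{FLMN1}. In the series $\tK$, the value $b=1$ gives the
Abhyankar--Moh--Suzuki curves. For $b\ge2$, integrality confines each $n_k$ with $k<g$
to a residue class modulo $b^2$, and the two choices of $a$ give Kashiwara's families
$\mathrm{II}^\pm$.
\end{parag}

\begin{smallremark}
Some members of $\tK$ with $g=2$ are missing from the list in the arXiv version of
\cite{Bod}. An example is $(\sg{4,18,41},9)$, the type of the curve parametrized by
$(x:1-x^5:x^9-2x^4)$.
\end{smallremark}

\begin{proposition}\label{Xdist}
The pairs in $\tX_1$ and $\tX_2$ are distributed.
\end{proposition}

\begin{proof}
A pair is distributed if and only if
$\sum_{\gamma\in\Gamma}x^{\lceil\gamma/d\rceil}=(1-x^d)/(1-x)^2$.

For $\tX_1$ we have $d=16m+1$, and the elements of $\Gamma$ are the numbers
$$
4m\gamma+4di+h(4md+4m+1),\qquad \gamma\in\sg{2,7},\quad 0\le i<m,\quad 0\le h<4 .
$$
Replacing the value $\gamma=2$ by $\gamma=3$ turns $\sg{2,7}$ into $\sg{3,4}$, and our
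pair into a member of $\tT_1$. The sum is unchanged: for both values of $\gamma$, the
number $\lceil(4m\gamma+h(4m+1))/d\rceil$ is $1$ if $h\le1$ and $2$ otherwise.

For $\tX_2$ put $E=9m+1$, so that $d=2E$ and $3\beta_g=dE+1$. Each element of $\Gamma$
is uniquely $\omega+3di$ with $i\ge0$ and
$$
\omega=6m\gamma+h\beta_g,\qquad \gamma\in\{0,2,3,\dots,E-1,E+1\},\quad 0\le h<6 .
$$
We have $3\omega/d=\gamma+hE+(h-2\gamma)/d$. So the numbers $\lceil3\omega/d\rceil$ are
$0,2,3,\dots,6E$, except that $4E$, $5E$, $5E+2$ and $6E$ are each replaced by their
successor. Of these four, only $6E=3d$ is divisible by $3$. Hence
$$
\textstyle\sum_\omega x^{\lceil\omega/d\rceil}=1+2x+3(x^2+\dots+x^{d-1})+2x^d+x^{d+1},
$$
and division by $1-x^3$ gives the required series.
\end{proof}

\section{Preliminaries on distributed pairs}

\begin{notations}\label{setup}
In Sections 2--4, $(\Gamma,d)$ is a distributed pair. Thus $\phi_g=d^2-3d+1$, and
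$R(jd)=T_j-T_{j-d}$ for $j\ge d-2$. Consequently
\begin{equation}\label{DP}
R(jd)\le T_j\ \text{ for all } j\in\Integ,\ \text{ with equality if } -2\le j<d .
\end{equation}
In particular $\mu\le d<3\mu$. We put
$$
n=n_g,\qquad \beta=\beta_g,\qquad t=n\beta-d^2,\qquad
\theta_k=\phi_k-(d/e_k)^2+3d/e_k .
$$
Note that $\theta_g=1$, and that $t$ does not depend on the order of
$\beta_0,\beta_1$. For a curve of type $(\Gamma,d)$, the number $-t$ is its
self-intersection on the minimal embedded resolution.
\end{notations}

\begin{lemma}\label{theta}
If $0\le k<g$ then $-e_k\theta_k\le t-1-t/e_k$, with equality if and only if $k=g-1$.
In particular, all $\theta_k$ are positive if $t\le1$.
\end{lemma}

\begin{proof}
The numbers $e_{l-1}\beta_l$ increase strictly with $l$, up to $n\beta=d^2+t$. By
\eqref{frob},
$$
\phi_g-e_k\phi_k=\sum_{l>k}e_{l-1}\beta_l\Big(\frac1{e_l}-\frac1{e_{l-1}}\Big)
\le(d^2+t)\Big(1-\frac1{e_k}\Big),
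$$
with equality only for $k=g-1$. Now substitute $\phi_g=d^2-3d+1$.
\end{proof}

\begin{lemma}\label{compare}
Let $0\le k<g$, $j\ge0$ and $B=\min(\beta_{k+1},\,d^2/e_k)$. Then
$$
T_j\le\sum_{h\ge0}R_k\big((jd-hB)/e_k\big).
$$
If $j<d$, this also holds with $B=\beta_{k+1}$.
\end{lemma}

\begin{proof}
By \ref{setup}, $T_j=\sum_{c\ge0}R(jd-cd^2)$. So $T_j$ is the number of solutions of
$$
e_k\gamma+\textstyle\sum_{l>k}h_l\beta_l+cd^2\le jd,\qquad
\gamma\in\Gamma_k,\quad 0\le h_l<n_l,\quad c\ge0 .
$$
The integer $h=\sum_{l>k}h_le_k/e_{l-1}+ce_k$ determines $c$ and the $h_l$, and
$\sum h_l\beta_l+cd^2\ge hB$. If $j<d$ then $c=0$.
\end{proof}

\section{Intermezzo: a binary quadratic form}

This section concerns the last generator only. If $g=1$ we choose the order
$\beta_0<\beta_1$, so that $n\le\mu<\beta$ in all cases. Up to and including
\ref{small}, {\it we assume that $t\ge2$}. The form
$$
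Q(x,y)=\beta x^2-2dxy+ny^2=\big((dx-ny)^2+tx^2\big)/n
$$
is then positive definite, of determinant $t$. Write $\phi=\phi_{g-1}$. By
\eqref{frob},
\begin{equation}\label{nphi}
n\phi=\beta-3d+1-t .
\end{equation}

\begin{parag}
For $0\le i\le n$ and $j\in\Integ$, define
$$
F(i,j)=T_j-\sum_{h=0}^{i-1}
\Big(\Big\lfloor\frac{jd-h\beta}n\Big\rfloor+\frac{1-\phi}2\Big).
$$
Let $S_i(y)$ be the number of elements $n\gamma+h\beta\le y$ with
$\gamma\in\Gamma_{g-1}$ and $0\le h<i$. We have
$R(jd)=\sum_{h<n}R_{g-1}((jd-h\beta)/n)$. Apply \eqref{symm} to the terms with $h<i$,
replace $h$ by $i-1-h$ in them, and use \eqref{nphi}. This gives
\begin{equation}\label{F}
F(i,j)=\big(T_j-R(jd)\big)+S_{n-i}(y)+S_i(-y-3d-t),\qquad y=jd-i\beta .
\end{equation}
All three summands are nonnegative, by \eqref{DP}.

Define the {\it trace\/} of a triple $(i,L,M)\in\Integ^3$ to be $i\beta-Ld+Mn$, and its
{\it discriminant\/} to be $L^2-4iM$. The {\it product\/} of two vectors $(x,y)$ and
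$(x',y')$ is the triple $(xx',\,xy'+x'y,\,yy')$. Its trace is the scalar product of the
two vectors with respect to $Q$.
\end{parag}

\begin{lemma}\label{pairing}
Let $(i,L,M)$ have trace at most $t$, with $0\le i\le n$. If $j_1+j_2=L-3$ then
$$
F(i,j_1)+F(i,j_2)\le\tfrac14\big(L^2-4iM+(j_1-j_2)^2-1\big).
$$
Equality holds if the trace is $t$.
\end{lemma}

\begin{proof}
Pair the term $h$ of $F(i,j_1)$ with the term $i-1-h$ of $F(i,j_2)$. If $\tau$ is the
trace then, by \eqref{nphi}, the two numerators add up to $n(M+\phi)-1+(t-\tau)$. So
the two integer parts add up to at least $M+\phi-1$, and to exactly this number if
$\tau=t$. Thus $F(i,j_1)+F(i,j_2)\le T_{j_1}+T_{j_2}-iM$, which is the stated bound.
\end{proof}

\begin{proposition}\label{diag}
There is a $Q$-orthogonal basis $(u,v)$, $(s,w)$ of $\Integ^2$ with $u,v,s,w\ge1$,
$Q(u,v)=1$ and $Q(s,w)=t$. With $\epsilon=uw-sv=\pm1$, we have
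$$
n=s^2+tu^2,\qquad d=sw+tuv,\qquad \beta=w^2+tv^2,\qquad ud-vn=\epsilon s .
$$
Every vector on which $Q$ is less than $t$ is a multiple of $(u,v)$.
\end{proposition}

\begin{proof}
Choose a reduced basis $\xi,\eta$, with $Q(\xi)=A$, $Q(\eta)=C$, scalar product $B$,
and $0\le2B\le A\le C$. The triple $(i,L,M)=\xi^2-\xi\eta+\eta^2$ has discriminant $-3$
and $i\ge1$. Its trace is $A-B+C$, which exceeds $it/n$ by the second expression for
$Q$. If the trace were at most $t$, we would have $i<n$, and \ref{pairing} with
$j_1=j_2$ would give $2F(i,j_1)\le-1$, which is impossible. Hence $A-B+C>t=AC-B^2$, that
is,
$$
(A-1)(C-1)\le B(B-1).
$$
This forces $A=1$, so $B=0$ and $C=t$.

Write $\xi=(u,v)$ and $\eta=(s,w)$, with signs such that $u,s\ge0$. Then
$Q(x,y)=(wx-sy)^2+t(vx-uy)^2$, which gives the formulas and the last assertion. If
$u=0$ then $n=1$. If $s=0$ then \eqref{nphi} reads $t\phi=2+t(v^2-3v-1)$, so $t=2$ and
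$\phi$ is even. Both are impossible, so $u,s\ge1$. Since $uw-sv=\pm1$ and $d>0$, we get
$v,w\ge0$. Finally $vw=0$ would give $\beta\le t<n$.
\end{proof}

The triples of trace exactly $t$ locate the small elements of $\Gamma$. Put
$$
U=\min(sw,\,tuv),\qquad V=t\min(uw,\,sv),
$$
so that $U\le d/2$ and $U(d-U)=V+V^2/t$.

\begin{proposition}\label{small}
Suppose that $2n\le d$. Then:
\begin{enumerate}
\item[(a)] $V<d$ and $\Gamma\cap(0,V]=\{\mu\}$. In particular $\mu\le V<2\mu$.
\item[(b)] $\Gamma$ has no element in $(0,\,V-U]$ or in $(d,\,d+V-2U]$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\beta>d^2/n\ge2d$. So $S_i(y)=R(y)$ whenever $i\ge1$ and $y\le2d$.

Let $l\in\Nat$ satisfy $lU<V$. Let $(i,L,M)$ be the product of $(s,w)$ and
$(s\pm lu,\,w\pm lv)$, where the sign is $+$ if $U=sw$ and $-$ otherwise. It has trace
$t$ and discriminant $l^2$. The inequality $lU<V$ gives $ls<tu$ for the sign $+$, and
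$lu<s$ for the sign $-$. So $i=s^2\pm lsu$ satisfies $0<i<n$.

Let $j_0=sw+lsv$ for the sign $+$, and $j_0=sw-luw$ for the sign $-$. For $c\in\Integ$
put $j(c)=j_0+c$ if $\epsilon=1$, and $j(c)=j_0-3-c$ if $\epsilon=-1$. From
$wd-s\beta=\epsilon tv$ and $vd-u\beta=-\epsilon w$ we find that the two arguments in
formula \eqref{F} for $F(i,j(c))$ are, in some order,
$$
y_c=cd+V-lU\qquad\text{and}\qquad -y_c-3d-t .
$$
Moreover $j(c)+j(c')=L-3$ when $c+c'=l-3$. In that case \ref{pairing} gives
$$
F(i,j(c))+F(i,j(c'))=T_c+T_{c'} .
$$

Take $(c,c')=(l-1,-2)$. Then $S_1((l-1)d+V-lU)\le T_{l-1}$. For $l=0$ this says $V<d$.
For $l=1,2$ it gives (b), the intervals being empty when $lU\ge V$.

Now take $l=0$ and $(c,c')=(0,-3)$. The two values of $j$ are $sw$ and $sw-3$, so the
first summand in \eqref{F} vanishes by \eqref{DP}. The only nonnegative argument is
$y_0=V$. Hence $R(V)=T_0+T_{-3}=2$.
\end{proof}

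\begin{corollary}\label{twofifths}
If $5\mu\le2d$, then $t\le2$ and $\theta_k\ge-1/9$ for all $k$. Equality is possible
only if $k=g-1$, $t=2$ and $n\in\{3,6\}$.
\end{corollary}

\begin{proof}
Suppose that $t\ge3$, and put $W=(V+1)/\mu$. By \ref{small}(a), $1<W\le2$. Apply
\ref{small}(b) to the elements $\mu$ and $3\mu>d$. We get $U\ge V+1-\mu$ and
$2U\ge d+V+1-3\mu$. So $U\ge\mu U_0$, where $U_0=\max(W-1,\ W/2-1/4)$, and therefore
$$
U(d-U)\ge\mu^2U_0(\tfrac52-U_0).
$$
The function $U_0(\frac52-U_0)-\frac38W^2$ of $W$ is concave on $[1,\frac32]$ and on
$[\frac32,2]$. Its values at $1,\frac32,2$ are $\frac3{16},\frac5{32},0$. So
$U(d-U)\ge\frac38(V+1)^2$, with equality only if $W=2$. On the other hand
$$
U(d-U)\le V+V^2/3=\tfrac38(V+1)^2-\tfrac1{24}(V-3)^2 .
$$
Hence $V=3$ and $\mu=2$, contrary to $\mu\ge n>t$. This proves $t\le2$.

If $t\le1$, use \ref{theta}. If $t=2$ then $n=s^2+2u^2$ is $3$ or at least $6$, and so
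is its multiple $e=e_k$ for $k<g$. By \ref{theta}, $-\theta_k\le(e-2)/e^2\le1/9$, with
equality only as stated.
\end{proof}

\section{Models}

We now start from the first generators. The lattice point count in the next proof is
the familiar one behind the Fibonacci staircase (cf.\ \cite{MS}).

\begin{proposition}\label{first}
If $(\Gamma,d)$ belongs to neither $\tO$ nor $\tK$ then, for one of the two orders of
$\beta_0,\beta_1$, there is a Markov pair $(a,b)$ such that
\begin{equation}\label{start}
a\beta_0\le bd\qquad\text{and}\qquad b^2\beta_1\le a^2\beta_0 .
\end{equation}
\end{proposition}

\begin{proof}
Write $\Gamma_1=\sg{p,q}$ with $p<q$. The integer $\nu=p^2-7pq+q^2$ is not zero.

Suppose that $\nu>0$, and take $\beta_0<\beta_1$. Then $\beta_1>6\mu>2d$, so $R(2d)=6$
gives $5\mu\le2d$, and \ref{twofifths} applies. If $8\mu\le3d$ then $\theta_0\le-1/9$.
Equality must hold, so $g=1$ and $d=8n/3$. If $8\mu>3d$ then $R(3d)=10$ forces
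$\beta_0+\beta_1\le3d$, whence $\theta_1\le pq-(p+q)^2/9=-\nu/9$. So $g=2$, $\nu=1$ and
$d=n(p+q)/3$. In both cases $n\in\{3,6\}$ and $\beta=(d^2+2)/n$, so the pair belongs to
$\tO$.

Thus $\nu<0$, that is, $q/p<(7+3\sqrt5)/2$. As $(a,b)$ runs over the Markov pairs, the
intervals $[a/a^*,\,a^2/b^2]$ and their images under $x\mapsto1/x$ cover
$[1,(7+3\sqrt5)/2)$. So we may assume that $a/a^*\le\beta_1/\beta_0\le a^2/b^2$.
Suppose that $a\beta_0>bd$. If $b<d$, then \ref{compare} gives
$$
T_b\le\big|\{(i,h)\in\Nat^2 : i/a+h/a^*<1\}\big|=\tfrac12(a+1)(a^*+1)-1=T_b-1 .
$$
So $b\ge d$, and in particular $a,a^*\ge2$.

Let $p'/q'$ be $\beta_1/\beta_0$ in lowest terms. If $p'/q'\ne a/a^*$ then
$1/(q'a^*)\le a^2/b^2-a/a^*=a/(a^*b^2)$, so $q'>a^*-1$. In any case $q'\ge a^*$ and
$p'\ge a$. Therefore
$$
(d-1)(d-2)=\phi_g+1\ge\phi_1+1\ge(a-1)(a^*-1)=(b-1)(b-2).
$$
It follows that $d=b$ and $\Gamma=\sg{a,a^*}$. This pair belongs to $\tK$, for the
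Markov pair $(b,a)$ and $(n_1,\kappa_1)=(a,-a)$, a contradiction.
\end{proof}

\begin{parag}\label{models}
For the rest of this section, assume \eqref{start}. We define recursively a pair
$(D,b)$, the {\it model at level $k$}, for $k$ in an initial segment of
$\{0,\dots,g-1\}$. It will satisfy
\begin{equation}\label{model}
b^2\phi_k=D^2-3bD+1\qquad\text{and}\qquad r:=bd-De_k\ge0 .
\end{equation}
In particular $b\mid D^2+1$. The model at level $0$ is $(a,b)$. Given the model at
level $k$, put
$$
m=n_{k+1},\qquad \kappa=mD^2-b^2\beta_{k+1}/e_{k+1}.
$$
Then $\kappa\equiv-m\pmod b$, and $\kappa\ge0$ if $k=0$. By \eqref{frob},
\begin{equation}\label{next}
b^2\phi_{k+1}=(mD)^2-3bmD+m+\kappa-m\kappa .
\end{equation}
\begin{itemize}
\item If $k+1<g$ and $\kappa=1$, the next model is $(mD,b)$.
\item If $k+1<g$ and $\kappa=0$, then $m=b^2$ because $m$ is prime to
$\beta_{k+1}/e_{k+1}$. The next model is $(bD,1)$.
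\item In all other cases we stop.
\end{itemize}
The number $r$ is zero at all levels or at none. As long as $b>1$, it has its initial
value, $D=a\beta_0/e_k\in\Gamma_k$, and $D\equiv a$ or $a^*\pmod{b^2}$. For the initial
pair, \eqref{start} gives $\mu\le d\min(a/b,b/a)$, strictly if $r>0$. So at every level
\begin{equation}\label{mult}
b\ge5\ \Longrightarrow\ 5\mu\le2d,\qquad\qquad b=2,\ r>0\ \Longrightarrow\ 2\mu<d .
\end{equation}
\end{parag}

\begin{lemma}\label{Dbound}
Let $(D,b)$ be the model at a level $k\ge1$.
\begin{enumerate}
\item[(a)] If $b=1$ then $D\ge3$, and $D=3$ implies $\Gamma_k=\sg{2,3}$.
\item[(b)] If $b=2$ then $D\ge9$ and $D\equiv1\pmod4$, and $D=9$ implies
$\Gamma_k=\sg{2,9}$.
\item[(c)] If $b\ge5$ then $D\ge2b^2$ or $(D,b)=(38,5)$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $D$ at least doubles at each step, it suffices to look at level $1$. If the first
step has $\kappa=0$, then $\Gamma_1=\sg{b^2,a^2}$ and the model is $(ab,1)$ with
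$ab\ge10$. Otherwise $D=an_1=a^*+cb^2$ for some integer $c$, and $\beta_1/e_1=1+ca$, so
$c\ge1$. This gives (a) and (b). If $c=1$ then $a\mid3b-1$, so $a\mid10$. For $b\ge5$
this leaves only $(a,b)=(2,5)$, where $D=38$.
\end{proof}

\begin{lemma}\label{arith}
Let $(a,b)$ be a Markov pair with $b\ge5$, and let $m,\kappa\ge2$ be integers with
$\kappa\equiv a^2m\pmod{b^2}$. Then $m\kappa-m-\kappa>b^2/9$.
\end{lemma}

\begin{proof}
Replacing $a$ by $a^*$ exchanges $m$ and $\kappa$, so assume $m\le\kappa$. Suppose that
$(m-1)(\kappa-1)\le b^2/9+1$. Then $m^2\le b^2/6$ and $m\kappa\le b^2/3$. Indeed, for
$b=5$ we have $m=2$ and $\kappa\le4$. For larger $b$ we have
$m\kappa\le2(m-1)(\kappa-1)+2$, while $m\le5$ if $b=13$ and $m\le b/3+2$ if $b\ge34$.

Put $p=(a^2m-\kappa)/b^2$ and $\nu=p^2-7pm+m^2$. The Markov equation gives
$$
b^4\nu=\kappa^2+(7b^2-2a^2)m\kappa-(6ab-1)m^2 .
$$
Here $\kappa\le b^2/6$, $|7b^2-2a^2|<7b^2$ and $2b^2\le6ab-1<16b^2$. So $-5<\nu<3$. But
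$\nu$ is nonzero and is a square modulo $9$ and modulo $5$, so $\nu=1$. Then $45m^2+4$
is a square, so $m\ge5$. Since $\kappa\le2a^2m$, the displayed identity gives
$7m\kappa\ge b^2+2m^2$. Hence
$$
m\kappa-m-\kappa\ge\tfrac4{35}b^2+\tfrac27m(m-1)-m>b^2/9,
$$
a contradiction.
\end{proof}

\begin{lemma}\label{kappa}
At every level which has a model, $\kappa\le1$.
\end{lemma}

\begin{proof}
Suppose that $\kappa\ge2$ and put $x=mD/b$. Then $x^2\ge m\beta_{k+1}/e_{k+1}\ge4$ and
$d/e_{k+1}\ge x$.

If $b\ge5$, then \eqref{next} and \ref{arith} give
$\theta_{k+1}\le\phi_{k+1}-x^2+3x<-1/9$. This contradicts \eqref{mult} and
\ref{twofifths}.

If $b\le2$, choose a multiple $j$ of $b$ with $|j+\frac32-x|\le1$; then $j\ge0$. By
\eqref{next}, $\phi_{k+1}\le x^2-3x$. So \eqref{symm} gives
$$
R(jd)\ge R_{k+1}(jx)\ge jx+\tfrac12(1-x^2+3x)
=T_j+\tfrac58-\tfrac12(j+\tfrac32-x)^2>T_j,
$$
contrary to \eqref{DP}.
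\end{proof}

The next lemma is a numerical substitute for B\'ezout's theorem with a curve of degree
$D$.

\begin{lemma}\label{bezout}
At a level $k$ which has a model, suppose that $\kappa<0$, and that $r>0$ or $d>D$.
Then $Dr/e_k\ge\min(1,-\kappa/m)$.
\end{lemma}

\begin{proof}
Suppose that $\sigma=Dr/e_k$ is less than both $1$ and $-\kappa/m$. We have
$Dd=e_k(D^2+\sigma)/b$. The number $\beta_{k+1}$ exceeds $e_k(D^2+\sigma)/b^2$, and so
does $d^2/e_k$ if $r>0$. So we may apply \ref{compare} with $j=D$ and some
$B>e_k(D^2+\sigma)/b^2$.

The terms with $h\ge b$ vanish. Let $E=(D^2+1)/b=b\phi_k+3D$. For $h=b-i$ with
$1\le i\le b$, the argument of $R_k$ is less than $iE/b$, and $iE/b>\phi_k$. Pairing
$i$ with $b-i$, we obtain
$$
T_D\le\sum_{i=1}^b\Big(\Big\lceil\frac{iE}b\Big\rceil-\frac{\phi_k+1}2\Big)
\le\frac{E(b+1)+(b-1)-b(\phi_k+1)}2=T_D-1 ,
$$
which is absurd.
\end{proof}

\section{Classification of distributed pairs}

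\begin{theorem}\label{main}
A pair $(\Gamma,d)$ is distributed if and only if it belongs to one of the series
$\tK$, $\tT_1$, $\tT_2$, $\tO$, $\tX_1$, $\tX_2$.
\end{theorem}

\begin{proof}
One implication is \ref{known} and \ref{Xdist}. For the other, let $(\Gamma,d)$ be
distributed. By \ref{first} we may assume \eqref{start} and use the models of
\ref{models}.

\medskip
{\bf The case $r=0$.}
Here $b\mid e_k$ at each level. Suppose that $\kappa\le0$ at a level $k<g-1$, and put
$e=e_k$ and $\rho=-\kappa/m$. By \eqref{frob}, $\phi_g>e\phi_k+(e-1)\beta_{k+1}$. As
$d=De/b$, this reads
$$
e\big(1+(e-1)\rho\big)<b^2 .
$$
So $\kappa\ne0$, since otherwise $e\ge m=b^2$. Now \ref{bezout} gives $d\le D$, so
$e=b$. Then $m<b$ and $-\kappa\equiv m\pmod b$, so $\rho\ge1$. This contradicts the
displayed inequality.

By \ref{kappa}, it follows that $\kappa=1$ at all levels below $g-1$. At level $g-1$,
equation \eqref{next} gives $(n-1)(1-\kappa)=b^2-1$. If $b=1$ then $\kappa=1$. If $b>1$
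then $b\mid n$ gives $1-\kappa\equiv1\pmod b$ and $0<1-\kappa\le b+1$. So $(n,\kappa)$
is $(b^2,0)$ or $(b,-b)$, and the pair belongs to $\tK$.

\medskip
{\bf The case $r>0$: the basic inequality.}
Let $k$ be the last level which has a model. If $k<g-1$ then $\kappa<0$ by
\ref{kappa}. If $k=g-1$ then \eqref{next} gives
\begin{equation}\label{top}
-(n-1)\kappa=r(Dn+bd-3b)-n+b^2>0 .
\end{equation}
So $\kappa<0$ in both cases. Hence $k\ge1$, and $D\ge3b$ by \ref{Dbound}. If $k=g-1$
then \eqref{top} also gives
$$
(n-1)(-\kappa-Dr)=r(D+bd-3b)-n+b^2>0 ,
$$
and \ref{bezout} shows that $Dr\ge e_k$.

We now define integers $l$ and $\lambda$, and change the meaning of $m$ in one case:
\begin{itemize}
\item if $Dr\ge e_k$, put $l=k$ and $m=\lambda=1$;
\item if $Dr<e_k$, put $l=k+1$, $m=n_{k+1}$ and $\lambda=-\kappa$.
\end{itemize}
Then $l<g$. Put $e=e_l$ and $z=Dr-\lambda e$. By \ref{bezout}, $z\ge0$. Moreover
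$$
n\mid e,\qquad e_k=me,\qquad bd=mDe+r,\qquad
b^2\phi_l=(mD)^2-3bmD+m+(m-1)\lambda .
$$
From the last two formulas,
$$
-b^2e\theta_l=(2m-1)z+m(\lambda-1)e+(D-3b)r+r^2/e>0 .
$$
So \ref{theta} gives $t\ge2$ and
\begin{equation}\label{basic}
(2m-1)z+m(\lambda-1)e+(D-3b)r+\frac{r^2+b^2t}e\ \le\ b^2(t-1),
\end{equation}
with equality if and only if $e=n$.

As $g\ge2$, we have $2n\le\mu\le d$. Thus \ref{diag} and \ref{small} apply, and we use
their notation. Consider the vector $\xi=(b,\,mDe/n)$. We have
\begin{equation}\label{cong}
nQ(\xi)=r^2+b^2t,\qquad r\equiv bd,\quad z\equiv Dr\pmod n .
\end{equation}
Our goal is to prove:
\begin{equation}\label{goal}
\lambda=1,\qquad e=n=Dr=r^2+b^2t,\qquad\text{and}\qquad
r=1\ \text{ or }\ (D,b,r)=(3,1,2).
\end{equation}

\medskip
{\bf Proof of \eqref{goal} when $t=2$.}
Since $e\le Dr$, inequality \eqref{basic} implies
$$
(D-3b)r+(r^2+2b^2)/(Dr)\le b^2 .
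$$
By \ref{Dbound}, $(D,b,r)$ is $(3,1,1)$, $(3,1,2)$, $(9,2,1)$ or $(38,5,1)$. In the
first three cases equality holds, so $e=Dr$ and \eqref{basic} is an equality; this is
\eqref{goal}. In the last case \eqref{basic} forces $z=0$ and $\lambda=1$, so $e=38$.
But $n$ divides both $e$ and $r^2+b^2t=51$, which is impossible.

\medskip
{\bf Proof of \eqref{goal} when $t\ge3$.}
Here $b\le2$, by \eqref{mult} and \ref{twofifths}. Note that $d/n>D/b\ge3$. We first
record two facts about the case $u=1$, in which $d=nv+\epsilon s$, $w=sv+\epsilon$ and
$v\ge3$.
\begin{enumerate}
\item[(A)] {\it If $u=1$ and $s\le\max(2,t-2)$, then $s=1$, or $s=2$ and $t\le4$.}
\item[(B)] {\it If $u=s=1$ and $2\mu<d$ then $n=4$. If $u=s=\epsilon=1$ then
$\mu\ge(n-2)v$.}
\end{enumerate}
For (A), let $2\le s\le t-2$. The inequality $V<d$ gives
$$
3(t-4)\le v(ts-s^2-t)<\max(s,t-s)\le t-2,
$$
so $t\le4$. For (B), we have $n=t+1\ge4$ and $\mu>V-U$. If $\epsilon=1$, this says that
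$\mu\ge(n-2)v$. If $\epsilon=-1$, it says that $\mu>(n-2)(v-1)$, and then $v\ge4$. In
both cases $2\mu\ge d$ for $n\ge5$.

We claim that
\begin{equation}\label{claim}
\xi=(u,v);\qquad\text{equivalently,}\quad u=b,\ \ s=r,\ \ \epsilon=1 .
\end{equation}

{\it Suppose that $b=1$ and $D\ge4$.} Then \eqref{basic} gives $r<t-1$. So
$nQ(\xi)<t(t+1)\le nt$, and \eqref{claim} follows from \ref{diag}.

{\it Suppose that $b=2$} and that \eqref{claim} fails. By \eqref{basic},
$$
z+3r<4(t-1).
$$
By \ref{diag}, either $\xi=2(u,v)$ or $Q(\xi)\ge t$. In the first case $u=1$ and
$r=2s$. In the second, $t(n-4)\le r^2<\frac{16}9(t-1)^2$, so $n\le2t$. In both cases
$u=1$ and $s\le t-2$. By (A), (B) and \eqref{mult}, $(s,t,n)$ is $(1,3,4)$ or
$(2,4,8)$. By \eqref{cong}, the former gives $r\equiv z\equiv2\pmod4$ and the latter
gives $r\equiv4\pmod8$. Each contradicts $z+3r<4(t-1)$.

{\it Suppose that $(D,b)=(3,1)$.} Then $\mu=2e_k$ and $3e_k<d<4e_k$, the last
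inequality because $R(d)=3$. So $d/2<\mu<2d/3$. Since $e\le3r$, \eqref{basic} gives
\begin{equation}\label{three}
z+r/3<t-1 .
\end{equation}
In particular $z\le t-2$. We have $3d=(9m+\lambda)e+z$, so the vector
$\xi'=(3,\,(9m+\lambda)e/n)$ satisfies $nQ(\xi')=z^2+9t$.

Assume that $\xi'=(u,v)$. Then $u=3$, $\epsilon=1$, $s=z$, $3w=sv+1$, $v\ge9$, $V=tsv$
and $d=sw+3tv$. As $3\nmid s$, there are three possibilities.
\begin{itemize}
\item If $s=1$ then $V<d/3<\mu$, contrary to \ref{small}(a).
\item If $s=2$ then $U=2w$. Since $2\mu>d$, \ref{small} gives $2V\ge2\mu>d+V-2U$. So
$2w>tv$, which is false.
\item If $s\ge4$ then $V<d$ and $t\ge s+2$ give $v(2s^2-3s-18)<s$, which is false.
\end{itemize}
So either $\xi'=3(u,v)$, in which case $u=1$ and $3s=z$; or $Q(\xi')\ge t$, in which
case $n\le t+5+4/t$, so that $u=1$ and $s\le2$. By (A), either $s=1$, or $s=2$ and
$t\le4$. By \eqref{cong}, $r\equiv\epsilon s$ and $z\equiv3\epsilon s\pmod n$. If
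\eqref{claim} fails then $r\ge n+\epsilon s$, and we reach a contradiction as follows.
\begin{itemize}
\item If $s=2$ (so $n=7$ or $8$), or if $s=1$ and $\epsilon=-1$, then $z\ge t-2$ and
$r\ge3$. This contradicts \eqref{three}.
\item If $s=\epsilon=1$ then $z\ge3$ and $r\ge n+1$, so \eqref{three} gives $n>8$. Then
(B) contradicts $\mu<2d/3$.
\end{itemize}
This completes the proof of \eqref{claim}.

Thus $n=r^2+b^2t$. Substituting this and $Dr=\lambda e+z$ in \eqref{basic}, we get
$$
2mz+(m+1)(\lambda-1)e+(e-n)\le3br-r^2-b^2-n/e .
$$
The right-hand side is less than $1$ if $b=1$, and less than $5$ if $b=2$; so it is
less than $n$. Hence $\lambda=1$ and $e=n$. Then equality holds, that is,
$2mz=3br-r^2-b^2-1$. Also $v=mD$, $V=trv$, and $r=s$ is prime to $b=u$. If $r=1$ then
$z=0$ and \eqref{goal} holds. The other solutions are excluded by \ref{small}(a):
\begin{itemize}
\item $b=1$, $r=2$, $z=0$. Then $2D=t+4$, so $D=t=4$ by (A), and $V=4e_k$. As
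$\phi_k=5$, the semigroup $\Gamma_k$ is $\sg{3,4}$ or $\sg{2,7}$. So $\Gamma$ has two
elements in $(0,V]$.
\item $b=2$, $r=5$, $z=0$. Then $t=5(D-5)/4\ge5$, whereas $V<d$ reads $v(6t-25)<5$.
\item $b=2$, $r=3$, $mz=2$. As $z=3D-9-4t$ is even, $z=2$, $m=1$ and $4t=3D-11$. Now
$V<d$ reads $v(2t-9)<3$, so $t=4$ and $D=9$. Then $V=108$ and $\mu=2n=50$, so $V>2\mu$.
\end{itemize}
This proves \eqref{goal}.

\medskip
{\bf End of the proof.}
It remains to identify $\Gamma_k$. If $t=2$, this is done by \ref{Dbound}. Let $t\ge3$.
Then $r=s=1$, $v=e_k$, $V=tv$ and $U=(v+1)/b$. By \ref{small}, $\mu$ is a multiple of
$v$ lying in $(V-U,\,V]$.

If $b=2$ then $\mu=tv$, so $\Gamma_k$ contains $t$ and $D=4t+1$. By \eqref{model} it
has as many gaps as $\sg{t,D}$, so the two semigroups are equal.

If $b=1$ then $t=D-1$, $d=Dv+1$, and $\mu$ is $(D-1)v$ or $(D-2)v$. In the first case
$R(d)=3$ and $\beta_{k+1}>d$ show that $D\in\Gamma_k$. Counting gaps again,
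$\Gamma_k=\sg{D-1,D}$. In the second case $D=4$, since for $D\ge5$ the element $2\mu$
would lie in $(d,\,d+V-2U]$. Then $\Gamma_k=\sg{2,7}$.

So $k=1$, and $\Gamma_1=\sg{p,q}$ is as in the table of \ref{types}. We have $e_1=mn$,
$d=r(mD^2+1)/b$ and $\beta=(d^2+t)/n$. If $m=1$ then $g=2$. Otherwise $g=3$ and
$\beta_2=n(mD^2+1)/b^2$, where $b^2\mid mD^2+1$. The pair therefore belongs to $\tT_1$,
$\tT_2$, $\tX_1$ or $\tX_2$.
\end{proof}

\section{Curves and spheres}

\begin{definition}
A {\it unicuspidal sphere of type $(\Gamma,d)$} is a $2$-sphere $\Sigma\subset\proj^2$
such that:
\begin{itemize}
\item $\Sigma$ represents $d$ times the class of a line;
\item $\Sigma$ is smoothly embedded except at one point, near which an
orientation-preserving chart takes it to a branch with semigroup $\Gamma$;
\item $\Gamma$ has $(d-1)(d-2)/2$ gaps.
\end{itemize}
\end{definition}

\begin{theorem}\label{spheres}
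\mbox{}
\begin{enumerate}
\item[(a)] The types of unicuspidal rational curves of degree at least $3$ are exactly
the pairs in $\tK$, $\tT_1$, $\tT_2$ and $\tO$. Equivalently, they are the distributed
pairs which lie in neither $\tX_1$ nor $\tX_2$.
\item[(b)] The type of a unicuspidal sphere is the type of such a curve, unless it is
$$
\big(\sg{12,18,67},\,20\big)\qquad\text{or}\qquad
\big(\sg{136,476,1092,18633},\,273\big).
$$
\end{enumerate}
\end{theorem}

\begin{parag}\label{tools}
We use four known results. Let $\knot$ be the knot of the branch, and let
$-2\varsigma(\alpha)$ be its Levine--Tristram signature at $e^{2\pi i\alpha}$. We only
evaluate $\varsigma$ away from its jumps.

(i) {\it The type of a unicuspidal sphere is distributed.} This is what the proof in
\cite{BL} shows. The complement of a regular neighbourhood of $\Sigma$ is a rational
homology ball, bounded by the $d^2$-surgery on $\knot$. For $0\le2j\le d-3$, the
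spin$^c$ structure of $\proj^2$ with Chern class $2j+3$ has correction term
$2T_j-2R(jd)$ on this surgery, and the term must vanish. The other values of $j$ follow
from \eqref{symm}.

(ii) (Litherland \cite{Lit}.) We have
$\varsigma(\alpha)=\sum_{k=1}^g\varsigma_{n_k,\,\beta_k/e_k}(\{e_k\alpha\})$, where
\begin{align*}
\varsigma_{p,q}(x)&=\tfrac12(p-1)(q-1)-\sum_{0<i<p}\big\lfloor q\,|x-i/p|\big\rfloor\\
&=\lfloor pqx\rfloor-\lfloor qx\rfloor
-\sum_{1\le i\le px}\big(2\lfloor qx-qi/p\rfloor+1\big),
\end{align*}
provided that $q(x-i/p)\notin\Integ$ for $0<i<p$. The second line follows from the
first by Hermite's identity.

(iii) (Viro \cite{Viro}, Gilmer \cite{Gil}; see \cite[Theorem 3.6]{MMP}.) For a
unicuspidal sphere, if $0<j<d$ and the denominator of $j/d$ is a prime power, then
$|2\varsigma(j/d)+1-2j(d-j)|\le1$. In particular
\begin{equation}\label{sig}
\varsigma(j/d)\ge j(d-j)-1 .
\end{equation}

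(iv) For an algebraic curve, \eqref{sig} holds whatever the denominator. Indeed, let
$N(\alpha)$ be the number of spectral numbers of the cusp in $(0,\alpha)$. Then
$\varsigma(\alpha)=\binom{d-1}2-N(\alpha)-N(1-\alpha)$ (see \cite{BN}), and
Varchenko's semicontinuity theorem gives $N(j/d)\le\binom{j-1}2$ (see
\cite[\S3]{FLMN1}).
\end{parag}

\begin{proof}[Proof of Theorem~\ref{spheres}]
By \ref{tools}(i), \ref{main} and \ref{known}, we need only consider a pair in $\tX_1$
or $\tX_2$. We use the notation of \ref{types}(c), so $(D,r,n,t)$ is $(4,1,4,3)$ or
$(3,2,6,2)$. Put $E=mD^2+1$ and $B=D^2m^2+2m$. Then $d=rE$ and $\beta_g=1+nB$.

Let $j\equiv1\pmod D$ be such that $\alpha=j/d$ lies in $(0,1/t)$, and put
$$
c=\lfloor n\alpha\rfloor\le r,\qquad I=(j-1)/D-cm,\qquad A=Dmj+I+cm .
$$
We compute the terms of \ref{tools}(ii), starting with the last. We have
$n\beta_g\alpha=jd+t\alpha$ and $\beta_g(\alpha-i/n)=A-iB+(r-i+t\alpha)/n$. Hence
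$$
\varsigma_{n,\beta_g}(\alpha)=jd-(2c+1)A+c(c+1)B-c .
$$
Next, $E\{n\alpha\}=D^2I+D-c$ and $\lfloor m\{n\alpha\}\rfloor=I$. Hence
$$
\varsigma_{m,E}(\{n\alpha\})=(m-1-2I)(D^2I+D-c)+D^2I(I+1)+I ,
$$
which is $0$ if $m=1$. On substituting $j=DI+1+Dcm$, these two terms add up to
$j(d-j)-D+1$. Finally $\{mn\alpha\}=(1-r\alpha)/D$, so
$$
\varsigma(j/d)=j(d-j)-D+1+\varsigma_{p,q}\big((1-r\alpha)/D\big).
$$
Now $\varsigma_{2,7}=1$ on $(\frac16,\frac3{14})$ and $\varsigma_{2,3}=0$ on
$(0,\frac16)$. Thus $\varsigma(j/d)=j(d-j)-2$, in violation of \eqref{sig}, whenever
$h$ is an integer and
\begin{align*}
j&=d-4h, & h/d&\in(\tfrac16,\tfrac3{14}) &&\text{for } \tX_1,\\
j&=3h-d, & h/d&\in(\tfrac5{12},\tfrac12) &&\text{for } \tX_2 .
\end{align*}
The two intervals have lengths $1/21$ and $1/12$. So such an $h$ always exists (for
$d=17$ take $h=3$), and (a) follows from \ref{tools}(iv).

For (b) we need $h/d$ to have a prime power denominator. Among odd prime powers, only
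$3,7,9,13$ fail to be the denominator of a fraction in the first interval. So a sphere
with type in $\tX_1$ has $d\mid819$, and $d=16m+1$ gives $d=273$. Among prime powers
not divisible by $3$, only $2,4,5,8$ fail for the second interval. So a sphere with
type in $\tX_2$ has $d\mid40$, and $d=18m+2$ gives $d=20$.
\end{proof}

We end by returning to the pencil $\Lambda_C$ of \cite{DM}, the only pencil which
contains $C$ and has the cusp as its sole base point.

\begin{corollary}\label{pencil}
Let $(\Gamma,d)$ be distributed, and let $\mu_1,\dots,\mu_N$ be the terms greater than
$1$ in the multiplicity sequence of the branch. Then $\tilde\nu=d^2-\sum\mu_i^2$ is
nonnegative. Consequently, for every unicuspidal rational curve $C\subset\proj^2$, the
pencil $\Lambda_C$ has rational general member and a dicritical of degree $1$.
\end{corollary}

\begin{proof}
We have $\tilde\nu=\mu_N-t$, so there is nothing to prove if $t\le2$. This covers
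$\tK$, $\tO$ and $\tX_2$. In $\tT_1$ and $\tX_1$ we have $\beta_g\equiv1\pmod n$, so
$\mu_N=n=t+1$. In $\tT_2$ we have $n=4t+1$ and $\beta_g\equiv3t+1\pmod n$, so the
Euclidean algorithm gives $\mu_N=t$. The last assertion follows from
\cite[Theorems 4.1 and 6.2]{DM}.
\end{proof}

\end{document}
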